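\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand\R{{\mathbb R}}
\def\KK{{\mathcal K}}
\def\GG{{\mathcal G}}
\def\SSS{{\mathcal S}}
\def\AAA{{\mathscr A}}
\def\mm{{\mathfrak m}}
\def\eps{{\varepsilon}}
\def\un{{\bf 1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defin}[theo]{Definition}
\newcommand{\step}[1]{\smallskip\noindent{\sl #1}}
\newcommand{\pf}[1]{\smallskip\noindent{\sl Proof of #1.}\ }

\begin{document}

\title[Keller-Segel equation beyond blow-up]
{Long time asymptotics beyond blow-up for the Keller-Segel equation: the parabolic-elliptic case in dimension $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
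We consider the parabolic-elliptic Keller-Segel equation in $\R^d$, $d\ge3$, starting from any nonnegative measure with finite mass $M$ and finite second moment. Solutions are continued through their singularities by mollifying the kernel and letting the mollification vanish. We obtain three results, none of which assumes symmetry or smallness.

(1) Every such solution resolves, as $t\to\infty$, into one Dirac mass and one heat kernel. The convergence holds in total variation, at an algebraic rate which is uniform over all data with given mass and second moment.

(2) The weight of the Dirac mass is the limit of the $\ell^2$ norm of the atoms of the solution. It is close to $M$ for concentrated data. When it is positive, the Dirac mass comes to rest.

(3) The aggregated part of the solution does not diffuse: its second moment grows more slowly than any power of $t$. This is the key estimate. It follows from a Nash type lower bound on the survival probability of a killed particle and from a convex entropy corrector at the scale of the mollification.
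\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines the large time behaviour of the parabolic-elliptic Keller-Segel equation in dimension $d\ge3$, for data of any size, and in particular after blow-up. The equation reads
\begin{equation}\label{eq:KS}
\partial_t f=\Delta f-\dv(f\nabla c),\qquad c=\KK*f\quad\hbox{in } (0,\infty)\times\R^d,
\end{equation}
where $\KK(z):=|z|^{2-d}/((d-2)|S^{d-1}|)$, so that $-\Delta c=f$. It models chemotactic cells \cite{KS} as well as self-gravitating Brownian particles \cite{SC}. The initial datum is a measure $f_0$ such that
\begin{equation}\label{eq:data}
f_0\ge0,\qquad \int_{\R^d}df_0=M\in(0,\infty),\qquad \int_{\R^d}|x|^2\,df_0\le M_2\in(0,\infty).
\end{equation}

In the plane, the mass decides the fate of the solution. Below $8\pi$ it converges to a self-similar profile \cite{BDP}, with the optimal rate obtained by Ega\~na and Mischler \cite{EM} (see also \cite{CD}). At $8\pi$ it concentrates in infinite time \cite{BCM,BC}. Above $8\pi$ it blows up, and it can be continued as a measure by regularizing the equation \cite{Po,DS,LSV}. For $d\ge3$ there is no critical mass. Data which are small in $L^{d/2}$ give global decaying solutions, while concentrated data of arbitrarily small mass blow up \cite{Bi,CPZ}. Blow-up may be self-similar, or it may be the collapse of a shell \cite{HMV,BCKSV,CGMN,GS}, and no classification is available without symmetry. A description of the large time behaviour for all data must therefore pass through singularities of unknown type.

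\smallskip
We continue the solution by softening the kernel, as is done in the plane in \cite{DS}. Fix a radial nonincreasing function $0\le\eta\in C_c^\infty(B(0,1))$ with integral one. For $\eps\in(0,1/2)$, set $\eta_\eps:=\eps^{-d}\eta(\cdot/\eps)$ and $\KK_\eps:=\KK*\eta_\eps$. The problem
\begin{equation}\label{eq:KSe}
\partial_tf^\eps=\Delta f^\eps-\dv(f^\eps\nabla c^\eps),\qquad c^\eps=\KK_\eps*f^\eps,\qquad f^\eps(0)=f_0,
\end{equation}
has a unique global solution. It is smooth for $t>0$ and has mass $M$. By Newton's theorem,
$$
\nabla\KK_\eps(z)=-k_\eps(z)\,z,\qquad C^{-1}(\eps+|z|)^{-d}\le k_\eps(z)\le C(\eps+|z|)^{-d},
$$
and $k_\eps(z)=k_0(z):=|S^{d-1}|^{-1}|z|^{-d}$ for $|z|\ge\eps$. To a measure $\rho\ge0$ and to $\eps\ge0$ we associate the {\it stress} $S_\eps[\rho]$. This is the measure with values in the nonnegative symmetric matrices given by
$$
\int\Psi:S_\eps[\rho]:=\frac12\iint_{x\ne y}\int_0^1k_\eps(x-y)\,\Psi(y+\theta(x-y)):(x-y)^{\otimes2}\,d\theta\,\rho(dx)\rho(dy).
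$$
We also set $V_\eps(\rho):=2\int\tr S_\eps[\rho]=\iint_{x\ne y}k_\eps(x-y)|x-y|^2\rho(dx)\rho(dy)$. By symmetrization, $\dv(\rho\nabla\KK_\eps*\rho)=\nabla^2:S_\eps[\rho]$. Hence
\begin{equation}\label{eq:virial}
\int|x|^2f^\eps(t)\,dx+\int_0^tV_\eps(f^\eps(s))\,ds\le M_2+2dMt .
\end{equation}
Moreover the free energy $\int f^\eps\log f^\eps-\frac12\int f^\eps c^\eps$ is nonincreasing on $(0,\infty)$.

\begin{defin}\label{def:sol}
A family of measures $(f_t)_{t\ge0}$ is a \emph{limit solution} of \eqref{eq:KS} with datum $f_0$ if, along some sequence $\eps\to0$, $f^\eps(t)$ converges narrowly to $f_t$ for every $t\ge0$.
\end{defin}

Every sequence $\eps\to0$ has a subsequence which defines a limit solution. Indeed, \eqref{eq:virial} gives tightness and bounds the variation of $t\mapsto\int\varphi f^\eps(t)$ for $\varphi\in C_c^2$, so that Helly's theorem applies. The limit satisfies $\partial_tf=\Delta f-\nabla^2:S$ with $S\ge S_0[f_t]\,dt$. The difference $S-S_0[f_t]\,dt$ is the analogue of Poupaud's defect measure \cite{Po}. If $f_0\in L^1\cap L^\infty$, every limit solution coincides with the classical solution as long as the latter is bounded. This follows from $\|\nabla\KK_\eps-\nabla\KK\|_{L^1}\le C\eps$ and Gronwall's lemma in the mild formulation.

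\medskip
Our first result describes the final state. We write $\Gamma_t(x):=(4\pi t)^{-d/2}e^{-|x|^2/4t}$.

\begin{theo}\label{theo:main}
Let $d\ge3$ and $\alpha:=1/(16d)$. There is a constant $C=C(d,\eta,M,M_2)$ with the following property. For every datum satisfying \eqref{eq:data} and every limit solution $f$, there exist $m\in[0,M]$ and points $x(t)\in\R^d$ such that
\begin{equation}\label{eq:main}
\bigl\|f_t-m\,\delta_{x(t)}-(M-m)\,\Gamma_t\bigr\|_{TV}\le C\,t^{-\alpha}\qquad\forall\,t\ge1 .
\end{equation}
\end{theo}

Thus, whatever singularities occur on the way, all the aggregates end up in a single point, and all the remaining mass diffuses freely. To our knowledge, the earlier work on the evolution after blow-up for $d\ge3$ is confined to radial solutions. Sire and Chavanis \cite{SC} described the growth of a central Dirac mass by formal and numerical methods. The closest rigorous result is due to Fl\"uchter \cite{Fl}. For the Neumann problem in a ball he constructs a minimal radial solution, and shows that an atom at the origin, once formed, absorbs all the mass. His proof uses the comparison principle for the cumulated mass, which has no nonradial counterpart. We do not claim that limit solutions are unique, and $m$ might depend on the sequence $\eps\to0$. We have not tried to optimize $\alpha$.

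\medskip
The second result identifies $m$ and locates the Dirac mass. Let
$$
N(t):=\sum_{x\in\R^d}f_t(\{x\})^2 .
$$

\begin{theo}\label{theo:atom}
In the setting of Theorem~\ref{theo:main}, the following hold.

{\rm(i)} $m^2=\lim_{t\to\infty}N(t)$, and $m^2\ge N(s)$ for almost every $s>0$. In particular, $m=0$ if and only if $f_s$ has no atom for almost every $s$.

{\rm(ii)} $m\ge M-C_d\,M_2^{1-2/d}$, where $C_d$ depends only on $d$.

{\rm(iii)} If $m>0$ and $x(t)$ is the position of the largest atom of $f_t$, then \eqref{eq:main} holds and there is $x_\infty\in\R^d$ such that $|x(t)-x_\infty|=O(t^{-\alpha/8})$.
\end{theo}

Up to the constant, the condition $C_dM_2^{1-2/d}<M$ is the classical blow-up criterion of \cite{Bi,CPZ}. By (ii), it forces a Dirac mass which survives forever. At the other end, (i) shows that every global classical solution approaches $M\Gamma_t$ at the uniform rate \eqref{eq:main}, with no decay assumed beforehand.

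\medskip
Both theorems rest on the next estimate, which says that aggregated mass does not diffuse.

\begin{theo}\label{theo:confine}
For every $\gamma\in(0,1/(2d)]$ there are $t_0$ and $C$, depending only on $d,\eta,M,M_2,\gamma$, such that every limit solution splits for $t\ge t_0$ as $f_t=\sigma_t+u_t$. Here $\sigma_t\ge0$, $0\le u_t\in L^\infty$, $\int_{t_0}^\infty\|u_t\|_{L^\infty}dt\le1/2$, and
\begin{equation}\label{eq:confine}
\int|x|^2\,d\sigma_T+\int_{t_0}^T\iint_{x\ne y}\frac{\sigma_t(dx)\,\sigma_t(dy)}{|x-y|^{d-2}}\,dt\le C\,T^{2\gamma}\qquad\forall\,T\ge t_0 .
\end{equation}
\end{theo}

The bound \eqref{eq:virial} only gives $CT$ on the right-hand side. That is useless here, because two aggregates at distance $\sqrt T$ need a time $T^{d/2}\gg T$ to meet. The difficulty is that nothing prevents infinitely many small clumps at all scales, which may move fast, merge or evaporate. The pressure $\sigma\Id$ has to be cancelled on all of them at once.

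We separate the mass into three classes. The cores are the clumps which are dense at the scale $\eps$. On them the attraction cancels the pressure, and we detect this with the entropy of the density smoothed at scale $\eps$. The second class is the mass which sits in a large Newtonian potential, or which is about to be reached by other mass. A covering argument shows that it amounts to a small fraction of the net stress. The rest evaporates with a probability that we bound from below, so it cannot stay in $\sigma$ for long.

The lower bound uses the logarithmic method of Nash \cite{Na,FS}. The favourable role of the sign $\dv\nabla c\le0$ is known from the regularity theory for singular drifts, see \cite{NU}. The convexity of the corrector comes from the formula which expresses the Hessian of the logarithm of a Gaussian mixture as a covariance, see \cite{Ef}. Apart from textbook results, the proofs are self-contained.

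\medskip
Section~\ref{sec:split} constructs the splitting for fixed $\eps$, and Section~\ref{sec:evap} contains the evaporation estimates. In Section~\ref{sec:stress} we let $\eps\to0$ and prove Theorem~\ref{theo:confine}. Theorems~\ref{theo:main} and~\ref{theo:atom} are proved in Section~\ref{sec:final}. Unless stated otherwise, constants depend only on $d,\eta,M,M_2,\gamma$ and on the indices they carry. They never depend on $\eps$.

\section{Splitting of the regularized solutions}\label{sec:split}

In this section and the next, $\eps$ and $\gamma\in(0,1/(2d)]$ are fixed and we drop the superscript $\eps$. We write $\tilde\rho:=\eta_\eps*\rho$, so that $-\Delta c=\tilde f$. Let $P_{s,t}$, $0<s\le t$, be the propagator of
\begin{equation}\label{eq:killed}
\partial_tv=\Delta v-\nabla c\cdot\nabla v=\Delta v-\dv(v\nabla c)-\tilde fv .
\end{equation}
It describes particles which follow the drift $\nabla c$ and are killed at rate $\tilde f$. It preserves positivity and is a contraction in $L^1$ and in $L^\infty$. Duhamel's formula gives
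\begin{equation}\label{eq:duh}
f(t)=P_{s,t}f(s)+\int_s^tP_{s',t}(f\tilde f)(s')\,ds' .
\end{equation}
The {\it survival probability} is the decreasing limit $q(s):=\lim_{t\to\infty}P_{s,t}^*1\in[0,1]$. It is a classical solution of
\begin{equation}\label{eq:q}
\partial_tq+\Delta q+\nabla c\cdot\nabla q=\tilde fq .
\end{equation}
For $g\ge0$ we have $\int(P_{s,t}g)\,q(t)=\int g\,q(s)=\lim_{t\to\infty}\|P_{s,t}g\|_{L^1}$.

\begin{lem}\label{lem:basic}
We have $\|P_{s,t}\|_{L^1\to L^\infty}\le C(t-s)^{-d/2}$. The function $Q(t):=\int f(t)q(t)\,dx$ satisfies
\begin{equation}\label{eq:Q}
0\le Q\le M,\qquad Q'=\int f\tilde fq\,dx .
\end{equation}
If $g\ge0$ and $\|g\|_{L^1}\le M$, then
\begin{equation}\label{eq:dilute}
\int g\,(1-q(s))\,dx\le C\|g\|_{L^\infty}^{1-2/d}.
\end{equation}
\end{lem}

\pf{Lemma~\ref{lem:basic}}
Solutions of \eqref{eq:killed} satisfy $\frac12\frac d{dt}\|v\|_{L^2}^2=-\|\nabla v\|_{L^2}^2-\frac12\int\tilde fv^2$. The adjoint equation satisfies the same identity backward in time. Both flows contract $L^1$, so Nash's inequality gives an $L^1\to L^2$ bound for each of them, and the $L^1\to L^\infty$ bound follows by duality. The identity in \eqref{eq:Q} follows from \eqref{eq:duh}. Finally, the left-hand side of \eqref{eq:dilute} equals $\int_s^\infty\!\int\tilde fP_{s,t}g$, which is at most $M\int_0^\infty\min(\|g\|_{L^\infty},CM\tau^{-d/2})\,d\tau$.
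\qed

\medskip
By \eqref{eq:duh}, $f\tilde f$ is the rate at which killed particles are reinjected. Few of them live for a long time.

\begin{lem}\label{lem:n}
There is $s_0\ge2$ such that the measure
$$
n(ds):=M\delta_{s_0}+\un_{s>s_0}\,\|P_{s,s+s^\gamma/2}(f\tilde f)(s)\|_{L^1}\,ds
$$
satisfies $n((T,T'))\le2\,(Q(T')-Q(T))+C/T$ for $s_0\le T<T'$. In particular its total mass is at most $C$.
\end{lem}

\pf{Lemma~\ref{lem:n}}
Let $p_s(\tau):=\|P_{s,s+\tau}(f\tilde f)(s)\|_{L^1}$. This is a nonincreasing function of $\tau$, with limit $Q'(s)$. For $\tau\ge1$, Lemma~\ref{lem:basic} gives
$$
p_s(2\tau)-Q'(s)\le CM\,p_s(\tau)\int_{2\tau}^\infty(\tau'-\tau)^{-d/2}d\tau'\le C_0\,\tau^{-1/2}p_s(\tau).
$$
Fix an integer $k\ge4/\gamma$, and take $s_0$ so large that $\tau_0:=2^{-k-1}s^\gamma\ge\max(1,4C_0^2)$ for $s\ge s_0$. Iterating $k$ times from $\tau_0$, we get
$$
p_s(s^\gamma/2)\le2Q'(s)+Cs^{-2}p_s(1).
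$$
For every integer $i\ge1$, \eqref{eq:duh} gives $\int_i^{i+1}p_s(1)\,ds\le\int_i^{i+1}\|P_{s,i+1}(f\tilde f)(s)\|_{L^1}ds\le M$. The claim follows by integration in $s$.
\qed

\medskip
For $t-t^\gamma>s_0$, let $v(t):=P_{t-t^\gamma,t}f(t-t^\gamma)$ be the density of the particles which have not been killed during the last $t^\gamma$ units of time. By \eqref{eq:duh},
\begin{equation}\label{eq:pieces}
v(t)=P_{s_0,t}f(s_0)+\int_{s_0}^{t-t^\gamma}P_{s,t}(f\tilde f)(s)\,ds .
\end{equation}
In this formula $t-s\ge t^\gamma\ge s^\gamma$. So the piece with label $s$ has $L^1$ norm at most $n(ds)$ and $L^\infty$ norm at most $C(t-s)^{-d/2}n(ds)$. We set
$$
a(t):=C_*\int_{s\le t-t^\gamma}(t-s)^{-d/2}\,n(ds),\qquad b(t):=\int_{s\le t-t^\gamma}(t-s)^{-1}\,n(ds),
$$
where $C_*$ is so large that $\|v(t)\|_{L^\infty}\le a(t)/2$. Lemma~\ref{lem:n} yields
\begin{equation}\label{eq:ab}
a\le Ct^{-\gamma d/2},\quad a\le Cb\le Ct^{-\gamma},\quad\int_T^\infty a\le CT^{-\gamma/2},\quad\int^Tb\le C\log T .
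\end{equation}
We fix $t_0\ge3$, independent of $\eps$, such that $t_0-t_0^\gamma>s_0$ and $\int_{t_0}^\infty a\le1/2$. For $t\ge t_0$ we define
$$
w:=v\,\exp\Bigl(\int_{t_0}^ta\Bigr),\qquad u:=\min(f,w),\qquad\sigma:=f-u=(f-w)_+ .
$$
Then $v\le w\le2v\le a$. We apply the inequality $\||x|^{1-d}*g\|_{L^\infty}\le C\|g\|_{L^1}^{1/d}\|g\|_{L^\infty}^{1-1/d}$ to each piece of \eqref{eq:pieces} and use $(d-1)/2\ge1$. With $c_u:=\KK_\eps*u$, this gives
\begin{equation}\label{eq:force}
\|\nabla c_u\|_{L^\infty}\le C\,\||x|^{1-d}*u\|_{L^\infty}\le Cb .
\end{equation}

\begin{lem}\label{lem:sigma}
There is a measure $\nu\ge0$ on $[t_0,\infty)\times\R^d$ such that
\begin{equation}\label{eq:sigma}
\partial_t\sigma=\nabla^2:\bigl(\sigma\Id-S_\eps[\sigma]\bigr)-\dv(\sigma\nabla c_u)+a\tilde\sigma-\nu .
\end{equation}
The mass $m(t):=\int\sigma(t)$ satisfies
\begin{equation}\label{eq:mass}
\nu([s,t]\times\R^d)=m(s)-m(t)+\int_s^ta\,m,\qquad m(t)\le m(s)\exp\int_s^ta .
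\end{equation}
Moreover,
\begin{equation}\label{eq:sigmaq}
\int_{t_0}^T\!\!\int\sigma q\,dx\,dt\le MT^\gamma .
\end{equation}
\end{lem}

\pf{Lemma~\ref{lem:sigma}}
Since $t-t^\gamma$ is increasing, \eqref{eq:pieces} shows that $v$ solves \eqref{eq:killed} with a nonnegative source. Therefore $g:=f-w$ satisfies
$$
\partial_tg-\Delta g+\dv(g\nabla c)\le(\tilde f-a)w=(\tilde\sigma+\tilde u-a)w\le a\tilde\sigma .
$$
By Kato's inequality, $\sigma=g_+$ satisfies the same inequality. This is \eqref{eq:sigma}, and \eqref{eq:mass} follows by integration. Next $\sigma\le f-v$, so that $\int\sigma(t)q(t)\le Q(t)-Q(t-t^\gamma)$. Integrating in $t$ and using \eqref{eq:Q}, we obtain \eqref{eq:sigmaq}.
\qed

\section{Evaporation estimates}\label{sec:evap}

The bounds \eqref{eq:Q} and \eqref{eq:sigmaq} control $\sigma$ wherever $q$ is not too small. For a point $(t,x)$, we measure the influence of the drift at time lag $s>0$ by
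$$
\omega(s):=\int\bigl(\tilde f(t+s,x+y)\,\Gamma_s(y)+|\nabla c(t+s,x+y)|\,|\nabla\Gamma_s(y)|\bigr)\,dy .
$$

\begin{lem}\label{lem:nash}
Let $\kappa:=1/32$. Assume that $\omega\le\omega_1+\omega_2$ with $\omega_i\ge0$ and
$$
\sup_{s>0}s\,\omega_1(s)\le K,\qquad\int_0^\infty\omega_1\le L,\qquad\int_0^\infty\omega_2\le\kappa .
$$
Then $q(t,x)\ge\exp(-C(1+K)(1+L))$, with a numerical constant $C$.
\end{lem}

\pf{Lemma~\ref{lem:nash}}
We translate $(t,x)$ to the origin.

\step{Step 1. A differential inequality.}
Let $\Phi\ge0$ be smooth, convex and nonincreasing on $[0,1]$, and let $\|\Phi\|:=\sup(\Phi(q)-q\Phi'(q))$. By \eqref{eq:q} and $\Delta c=-\tilde f$,
$$
(\partial_s+\Delta)\Phi(q)=\Phi''(q)|\nabla q|^2-\dv(\Phi(q)\nabla c)-\tilde f\,(\Phi(q)-q\Phi'(q)).
$$
Hence $Y(s):=\int\Phi(q(s))\Gamma_s$ satisfies, for $0<s'<s$,
\begin{equation}\label{eq:Y}
Y(s')+\int_{s'}^s\!\int\Phi''(q)|\nabla q|^2\,\Gamma_\tau\,dy\,d\tau\le Y(s)+\|\Phi\|\int_{s'}^s\omega .
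\end{equation}
Call a pair $(s,\delta)$ {\it admissible} if the set $\{q(s)<\delta\}$ has $\Gamma_s$-measure at most $\kappa$. The computation above also applies to $P_{\cdot,T}^*1$ in place of $q$. Taking $\Phi(q)=1-q$ and letting $T\to\infty$, we find $\int(1-q(s))\Gamma_s\le\int_s^\infty\omega$. So $(s,1/2)$ is admissible for large $s$.

\step{Step 2. Iteration.}
Let $(s,\delta)$ be admissible. Put $\beta:=\max(8,16K/\kappa^2)$ and
$$
\Phi(q):=\log\frac{q+\delta}{q+\delta e^{-\beta}} .
$$
Then $0\le\Phi\le\beta$, $\|\Phi\|\le\beta+1$, $\Phi''\ge(\Phi')^2$, and $\Phi(q)\le1$ for $q\ge\delta$. Also, $\Phi(q)<\beta/2$ implies $q>\delta e^{-\beta/2}$. By admissibility, $Y(s)\le1+\kappa\beta$. The Gaussian Poincar\'e inequality and \eqref{eq:Y} show that, as long as $\int_{s'}^s\omega_1\le\kappa$,
\begin{equation}\label{eq:Y2}
Y(s')+\int_{s'}^s\Var_{\Gamma_\tau}\bigl(\Phi(q(\tau))\bigr)\frac{d\tau}{2\tau}\le1+\kappa\beta+2\kappa(\beta+1)\le\frac\beta4 .
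\end{equation}
If $\int_0^s\omega_1\le\kappa$, we let $s'\to0$ and obtain $q(0,0)>\delta e^{-\beta/2}$.

Otherwise, choose $0<s_2<s_1<s$ with $\int_{s_2}^{s_1}\omega_1=\int_{s_1}^s\omega_1=\kappa/2$. Then $\log(s_1/s_2)\ge\kappa/(2K)$. By \eqref{eq:Y2}, there is $s_*\in[s_2,s_1]$ at which the variance is at most $\beta K/\kappa$, while $Y(s_*)\le\beta/4$. By Chebyshev's inequality, the set $\{\Phi(q(s_*))\ge\beta/2\}$ has $\Gamma_{s_*}$-measure at most $16K/(\kappa\beta)\le\kappa$. Thus $(s_*,\delta e^{-\beta/2})$ is admissible, and $\int_{s_*}^s\omega_1\ge\kappa/2$.

The second alternative can occur at most $2L/\kappa$ times, which proves the lemma.
\qed

\medskip
Let $r_j:=2^{-j}$, and let $J_\eps$ be the integer such that $\eps\le r_{J_\eps}<2\eps$. For $0\le j\le J_\eps$, the present and the future concentration of $\sigma$ at scale $r_j$ are
$$
\lambda_j(t,x):=r_j^{2-d}\sigma(t,B(x,2r_j)),\qquad
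\Lambda_j(t,x):=\sup_{0\le s\le r_j^2}r_j^{2-d}\sigma(t+s,B(x,r_j)).
$$
For $K\ge1$ and $J\le J_\eps$, define the set of {\it good points}
$$
\GG(K,J):=\Bigl\{(t,x):\ \Lambda_j\le K\ \hbox{ and }\ \sum_{i\le j}\Lambda_i\le K(1+j)^{3/4}\ \hbox{ for all } j\le J\Bigr\}.
$$
Given $T\ge t_0$, we denote by $\mm$ the measure $\sigma\,dt\,dx$ on $[t_0,T]\times\R^d$. Since $\eta$ is bounded from below near the origin, $f(B(x,c\eps))\le C\eps^d\tilde f(x)$ for some $c>0$. Covering by balls of radius $c\eps/2$, we deduce
\begin{equation}\label{eq:lowdens}
\int_{B(y,r)}\sigma\,\un_{\tilde f\le h}\,dx\le Chr^d\qquad\hbox{for all } y\in\R^d,\ r\ge\eps,\ h>0.
\end{equation}

\begin{lem}\label{lem:good}
Let $1\le H_0\le H$ be powers of two and let $J\le J_\eps$. Assume that $r_J\le1/(HT)$ or that $J=J_\eps$. Then
$$
\mm\bigl(\GG(K,J)\cap\{H_0<\tilde f\le H\}\bigr)\le C_KT^\gamma H_0^{-1/2},\qquad
\mm\bigl(\GG(K,J)\cap\{\tilde f\le H\}\bigr)\le C_KT^{2\gamma}.
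$$
\end{lem}

\pf{Lemma~\ref{lem:good}}

\step{Step 1. Lower bound on $q$ at good points.}
Both $\Gamma_s(y)$ and $(|\nabla\Gamma_s|*|\cdot|^{1-d})(y)$ are bounded by $Cs^{-1/2}(\sqrt s+|y|)^{1-d}$. After convolution with $\eta_\eps$, we obtain
$$
\omega(s)\le Cs^{-1/2}\int\frac{f(t+s,y)\,dy}{(\eps+\sqrt s+|x-y|)^{d-1}} .
$$
For $s\ge1$ this is at most $Cs^{-d/2}$. For $s\le1$, the contributions of $u$ and of the region $|x-y|\ge1$ are at most $Cs^{-1/2}$, by \eqref{eq:force}. Fix $j\le J$ and cut the remaining region into dyadic annuli. We get $\omega\le\omega_1+\omega_2$, with $\omega_1(s)=Cs^{-d/2}$ for $s>1$ and
\begin{align*}
\omega_1(s)&=Cs^{-1/2}\Bigl(1+\sum_{i\le j,\ r_i^2\ge s}\frac{\Lambda_i}{r_i}\Bigr)\qquad\hbox{for } s\le1,\\
\omega_2(s)&=Cs^{-1/2}\,\un_{s\le r_j^2}\int_{B(x,r_j)}\frac{\sigma(t+s,y)\,dy}{(\eps+|x-y|)^{d-1}} .
\end{align*}
If $j=J_\eps$, the last integral is at most $C\Lambda_j/r_j$, and we may take $\omega_2=0$. At a good point, $s\,\omega_1\le CK$ and $\int\omega_1\le CK(1+j)^{3/4}$. Lemma~\ref{lem:nash} gives
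$$
q\ge\exp\bigl(-CK^2(1+j)^{3/4}\bigr)\ge c_K\,r_j^\gamma\qquad\hbox{on }\ \GG(K,J)\setminus E_j,
$$
where $E_j:=\{\int\omega_2>\kappa\}$ is empty for $j=J_\eps$. By \eqref{eq:lowdens}, the integral of $(\eps+|x-y|)^{1-d}$ against $\sigma\un_{\tilde f\le h}\,dx$ over $B(y,r_j)$ is at most $Chr_j$. Fubini's theorem and Chebyshev's inequality then give
$$
\mm(E_j\cap\{\tilde f\le h\})\le ChTr_j^2 .
$$

\step{Step 2. Summation.}
For a power of two $h\in[1,H]$, take $j:=\min(J,\lceil\log_2(hT)\rceil)$. Then $r_j\ge1/(2hT)$. By assumption, either $r_j\le1/(hT)$ or $j=J_\eps$, so that $\mm(E_j\cap\{\tilde f\le h\})\le C/h$ in both cases. Using \eqref{eq:Q} in the first line and \eqref{eq:sigmaq} in the second, we find
\begin{align*}
\mm(\GG(K,J)\cap\{h/2<\tilde f\le h\})&\le C_K(hT)^\gamma/h+C/h,\\
\mm(\GG(K,J)\cap\{\tilde f\le1\})&\le C_KT^{2\gamma}+C .
\end{align*}
We conclude by summing over $h$, since $\gamma\le1/2$.
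\qed

\medskip
The future concentration $\Lambda_j$ can exceed the present one only if some stress brings mass in. The next lemma shows that few points meet much stress at many scales. For a finite measure $\AAA\ge0$ on $\R\times\R^d$, set
$$
D_j(t,x):=r_j^{-d}\,\AAA\bigl((t-2r_j^2,t+2r_j^2)\times B(x,3r_j)\bigr),
$$
and denote by $|\AAA|$ the total mass of $\AAA$.

\begin{lem}\label{lem:count}
Let $K_1,K_2\ge1$, $J\le J_\eps$ and $\SSS:=\{\sum_{j\le J}\lambda_j\le K_1\}$. Outside a set of $\mm$-measure at most $CK_1|\AAA|/K_2$, every point of $\SSS$ satisfies
$$
D_j\le K_2,\qquad\sum_{i\le j}D_i\le CK_1K_2(1+j)^{3/4}\qquad\forall\,j\le J .
$$
Such a point belongs to $\GG(CK_1K_2,J)$ as soon as it satisfies
\begin{equation}\label{eq:future}
\Lambda_j\le\lambda_j+CD_j+(1+J)^{-1}\qquad\forall\,j\le J .
\end{equation}
The constants do not depend on $J$.
\end{lem}

\pf{Lemma~\ref{lem:count}}
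A ball of radius $r_j$ which contains a point where $\lambda_j\le\lambda$ has $\sigma(t)$-mass at most $\lambda r_j^{d-2}$. Therefore
\begin{equation}\label{eq:cyl}
\mm(\mathcal Q\cap\{\lambda_j\le\lambda\})\le C\lambda r_j^d
\end{equation}
for every parabolic cylinder $\mathcal Q$ of radius comparable to $r_j$.

Each point of $\SSS$ where $D_j>K_2$ for some $j\le J$ is the centre of a cylinder of radius $3r_j$ with $\AAA$-measure larger than $K_2r_j^d$. Vitali's covering lemma and \eqref{eq:cyl} with $\lambda=K_1$ show that these points have $\mm$-measure at most $CK_1|\AAA|/K_2$.

For $p=1,2,4,\dots$, let
$$
Z_p:=\sum_{j<p,\ j\le J}D_j\,\un_{\lambda_j\le p^{-1/2}} .
$$
By Fubini's theorem and \eqref{eq:cyl}, $\int Z_p\,d\mm\le Cp^{1/2}|\AAA|$. So the union over $p$ of the sets $\{Z_p>K_2p^{3/4}\}$ has measure at most $C|\AAA|/K_2$. At a point of $\SSS$, at most $K_1p^{1/2}$ indices satisfy $\lambda_j>p^{-1/2}$. Outside the exceptional sets we thus have
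$$
\sum_{j<p,\ j\le J}D_j\le K_2p^{3/4}+K_1K_2p^{1/2}.
$$
This proves the first assertion, and the second one follows at once.
\qed

\medskip
To check \eqref{eq:future}, fix $\varphi_0\in C_c^\infty(B(0,2))$ with $\un_{B(0,1)}\le\varphi_0\le1$, and test \eqref{eq:sigma} against $\varphi:=\varphi_0((\cdot-x)/r)$, where $r=r_j\in[\eps,1]$. By \eqref{eq:ab} and \eqref{eq:force},
\begin{multline}\label{eq:local}
\sigma(t+s,B(x,r))\le\sigma(t,B(x,2r))+\int_t^{t+s}\!\!\int\nabla^2\varphi:(\sigma\Id-S_\eps[\sigma])\,dt'\\
+\frac C{r^2}\int_t^{t+s}b(t')\,\sigma(t',B(x,3r))\,dt' .
\end{multline}
As a first application, we show that the mass outside the cores has a uniformly integrable density.

\begin{lem}\label{lem:UI}
For every $K_0\ge1$ and $T\ge t_0$,
$$
\lim_{H\to\infty}\ \sup_\eps\ \mm\bigl(\{\sigma(t,B(x,2\eps))\le K_0\eps^{d-2}\}\cap\{\tilde f>H\}\bigr)=0 .
$$
\end{lem}

\pf{Lemma~\ref{lem:UI}}
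Take $J=J_\eps$ and $\AAA:=(\sigma+\tr S_\eps[\sigma])\,dt$ on $[t_0,T+1]\times\R^d$. Then \eqref{eq:future} holds everywhere by \eqref{eq:local}, and $|\AAA|\le CT$ by \eqref{eq:virial}. On the set under consideration,
$$
\sum_{j\le J_\eps}\lambda_j\le CK_0+C\int k_\eps(x-y)|x-y|^2\sigma(t,y)\,dy .
$$
The last integral has $\mm$-integral at most $CT$. For $K_1\ge2CK_0$, Chebyshev's inequality and Lemmas~\ref{lem:count} and~\ref{lem:good} bound the measure in the statement by
$$
CT/K_1+CK_1T/K_2+C_{K_1,K_2}T^\gamma H^{-1/2}.
$$
We let $H$, then $K_2$, then $K_1$ tend to infinity.
\qed

\section{Effective stress - Proof of Theorem~\ref{theo:confine}}\label{sec:stress}

We restore the superscript $\eps$ and consider a limit solution $f$. By \eqref{eq:virial}, \eqref{eq:sigma}, \eqref{eq:mass} and Helly's theorem, we may pass to a subsequence with the following properties.
\begin{itemize}
\item $\sigma^\eps(t)\to\sigma_t$ narrowly for every $t\ge t_0$. Then $u^\eps(t)\to u_t:=f_t-\sigma_t$ and $m^\eps(t)\to m(t):=\sigma_t(\R^d)$.
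\item $n^\eps\to n$ vaguely. Then $a^\eps$ and $b^\eps$ converge weakly-$*$ in $L^\infty$ to the functions $a$ and $b$ built from $n$. These still satisfy \eqref{eq:ab} and $\int_{t_0}^\infty a\le1/2$.
\item $S_\eps[\sigma^\eps]\,dt\to S$ vaguely on $[t_0,\infty)\times\R^d$.
\end{itemize}
Since $\|u_t\|_{L^\infty}\le\liminf a^\eps(t)$, the assertions of Theorem~\ref{theo:confine} on $u$ hold, and only \eqref{eq:confine} remains to be proved. We introduce the {\it effective stress} and the off-diagonal stress
$$
\Pi:=\sigma_t\,dt\,\Id-S,\qquad S_{\rm off}:=S_0[\sigma_t]\,dt .
$$
With $\Omega_T:=[t_0,T)\times\R^d$, we set
$$
I(T):=\int|x|^2d\sigma_T,\qquad E(T):=(|\Pi|+\tr S_{\rm off})(\Omega_T),
$$
and
$$
U(T):=\sup_{H}\,\limsup_{\eps\to0}\int_{t_0}^T\!\!\int\sigma^\eps\,\un_{\tilde f^\eps\le H}\,dx\,dt .
$$
The quantity $U$ measures the time spent in $\sigma$ by mass of bounded density. Clearly $U(T)\le MT$ and $U(T+2)\le U(T)+2M$. We show that only this mass exerts a net pressure.

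\begin{lem}\label{lem:core}
There is $c>0$ such that $c\,E(T)\le CU(T)-\tr\Pi(\Omega_T)$ for all $T\ge t_0$.
\end{lem}

\pf{Lemma~\ref{lem:core}}
Fix a symmetric matrix $A$ with $\frac12\Id\le A\le\frac32\Id$. Let $G$ be the probability density proportional to $\exp(-Az\cdot z/2\eps^2)$. In Steps 1 to 3 we omit the superscript $\eps$ on $\sigma$ and set
$$
g_0:=G*\sigma,\qquad g:=g_0+\eps^{-2},\qquad\ell:=\log(\eps^2g),
$$
so that $0\le\ell\le C|\log\eps|$.

\step{Step 1. A nonnegative matrix.}
Let $\Cov(y)$ be the covariance matrix of the probability density $z\mapsto G(y-z)(\sigma(z)+\eps^{-2})/g(y)$. Differentiating twice, we find
$$
A+\eps^2\nabla^2\ell=\eps^{-2}A\Cov A\ge0 .
$$
Consequently $\Xi:=A+\eps^2\nabla^2G*\ell$ is nonnegative, and
\begin{equation}\label{eq:trXi}
\int\sigma\tr\Xi\,dx\le C\eps^{-2}\int g_0\tr\Cov\,dy .
\end{equation}

\step{Step 2. The cores do not contribute to \eqref{eq:trXi}.}
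Put
\begin{align*}
e(y)&:=\eps^{-2}\int|y-z|^2G(y-z)\sigma(z)\,dz,\\
p(y)&:=\iint|z-z'|^2G(y-z)G(y-z')\sigma(z)\sigma(z')\,dz\,dz' .
\end{align*}
Then $\int e\le CM$. Also $\int p\le CV_\eps(\sigma)$, because $G*G\le Ck_\eps$. The variance is at most the second moment about $y$, which gives
\begin{equation}\label{eq:cov1}
\eps^{-2}g_0\tr\Cov\le e+Cg_0 .
\end{equation}
The variance is also half the mean square distance between two independent samples. Hence $2g^2\tr\Cov\le p+C(e+g_0+\eps^{-2})$. For $K\ge1$ we deduce
\begin{equation}\label{eq:cov2}
\eps^{-2}g_0\tr\Cov\le\frac CK\,(p+e+g_0)\qquad\hbox{on }\ \{g_0\ge K\eps^{-2}\}.
\end{equation}
On the complementary set we use \eqref{eq:cov1}, whose integral there is at most
$$
C\int\sigma(z)\int\Bigl(1+\frac{|y-z|^2}{\eps^2}\Bigr)G(y-z)\,\un_{g_0(y)<K\eps^{-2}}\,dy\,dz .
$$
The inner integral is always at most $C$. If $\sigma(B(z,2\eps))>K_0\eps^{d-2}$, then $g_0(y)\ge cK_0\eps^{-2}\exp(-C|y-z|^2/\eps^2)$. In that case the inner integral is at most $\vartheta(K_0/K)$, for a function $\vartheta$ which tends to $0$ at infinity. By \eqref{eq:virial} and \eqref{eq:cov2},
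$$
\int_{t_0}^T\!\!\int\sigma\tr\Xi\le\frac{CT}K+CT\vartheta(K_0/K)+C\,\mm\bigl(\{\sigma(t,B(x,2\eps))\le K_0\eps^{d-2}\}\bigr).
$$
By Lemma~\ref{lem:UI}, the upper limit of the last measure as $\eps\to0$ is at most $U(T)$. We let $K_0\to\infty$ and then $K\to\infty$. Along a further subsequence, $\sigma\tr\Xi\,dt\,dx$ converges vaguely to a measure $\pi_A\ge0$ such that
\begin{equation}\label{eq:pi}
\pi_A(\Omega_T)\le CU(T).
\end{equation}

\step{Step 3. The corrector.}
Let $0\le\chi\in C_c^\infty((t_0,\infty)\times\R^d)$ and $\Theta(s):=\int_0^s\log(1+\eps^2s')\,ds'$. The function $\sigma$ is locally Lipschitz in time with values in $L^1$. We integrate the time derivative of $\eps^2\int\chi\,\Theta(g_0)\,dx$ and obtain
\begin{equation}\label{eq:corr}
\int\langle\partial_t\sigma,\psi\rangle\,dt=-\eps^2\iint\partial_t\chi\,\Theta(g_0)=O(\eps^2|\log\eps|),\qquad\psi:=\eps^2G*(\chi\ell).
\end{equation}
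Putting all derivatives on $G$, we see that, uniformly in $(t,x)$,
$$
\psi=O(\eps^2|\log\eps|),\qquad\nabla\psi=O(\eps|\log\eps|),\qquad\nabla^2\psi=\chi\,(\Xi-A)+O(\eps|\log\eps|).
$$
Fix $r>0$ and a continuous nonincreasing function $\zeta$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Write $S_\eps[\sigma]=S_\eps^{<r}+S_\eps^{>r}$ by inserting $\zeta(|x-y|/r)$ and $1-\zeta(|x-y|/r)$ in the definition of the stress. Both parts are nonnegative.

We now insert \eqref{eq:sigma} in \eqref{eq:corr}. The terms containing $c_u$, $a$ and $\nu$ tend to zero, because they involve only $\psi$ and $\nabla\psi$. So does the term containing $S_\eps^{>r}$, which is at most $Cr^{1-d}\|\nabla\psi\|_{L^\infty}$ at each time. The error in $\nabla^2\psi$ is negligible by \eqref{eq:virial}. Since $\Xi:S_\eps^{<r}\ge0$, we are left with
$$
\iint\chi\,A:(\sigma\Id-S_\eps^{<r})=\iint\chi\,\Xi:(\sigma\Id-S_\eps^{<r})+o(1)\le\iint\chi\,\sigma\tr\Xi+o(1).
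$$

\step{Step 4. Conclusion.}
For fixed $r$, the measure $S_\eps^{>r}dt$ converges to the corresponding part of $S_{\rm off}$, by narrow convergence of $\sigma^\eps(t)$. Letting $\eps\to0$ and then $r\to0$, we get $S\ge S_{\rm off}$ and
$$
A:\Pi^0\le\pi_A,\qquad\hbox{where }\ \Pi^0:=\Pi+S_{\rm off}.
$$
This inequality also holds on the slice $t=t_0$, where $\Pi^0=-S\le0$.

Apply it to $A=\Id\pm F/2$, where $F$ runs over a basis of the symmetric matrices made of elements of norm one. Let $\pi$ be the sum of the corresponding measures $\pi_A$. Then $\pm F:\Pi^0\le2(\pi-\tr\Pi^0)$ for each $F$. Therefore $\pi-\tr\Pi^0\ge0$ and $|\Pi^0|\le C(\pi-\tr\Pi^0)$. It follows that
$$
|\Pi|+\tr S_{\rm off}\le C(\pi-\tr\Pi^0+\tr S_{\rm off})=C(\pi-\tr\Pi),
$$
and \eqref{eq:pi} concludes the proof.
\qed

\medskip
For $R\ge1$, let $\varphi_R(x):=2R(\sqrt{R^2+|x|^2}-R)$. This function is convex and has linear growth. It satisfies $|\nabla\varphi_R|\le2|x|$ and $0\le\nabla^2\varphi_R\le2\Id$. As $R\to\infty$, it increases to $|x|^2$ and its Hessian tends to $2\Id$.

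\begin{lem}\label{lem:vir}
For all $T\ge t_0$ and $R\ge1$,
$$
I(T)+E(T)+\limsup_{\eps\to0}\int_{\Omega_T}\varphi_R\,d\nu^\eps\le C\bigl(U(T)+\log^2T\bigr).
$$
\end{lem}

\pf{Lemma~\ref{lem:vir}}
We test \eqref{eq:sigma} against $\varphi_R$. The integrals of functions of linear growth against $\sigma^\eps(t)$ converge, by \eqref{eq:virial}. The term $\int_{\Omega_T}\nabla^2\varphi_R:S_\eps[\sigma^\eps]$ has a nonnegative integrand and is lower semicontinuous. Hence
\begin{equation}\label{eq:virR}
\int\varphi_R\,d\sigma_T+\limsup_{\eps\to0}\int_{\Omega_T}\varphi_R\,d\nu^\eps\le C+\int_{\Omega_T}\nabla^2\varphi_R:\Pi+\int_{t_0}^T\bigl(Cb\sqrt I+aI\bigr)\,dt .
\end{equation}
We drop the second term, let $R\to\infty$, and use Lemma~\ref{lem:core} and \eqref{eq:ab}. With $I^*:=\sup_{[t_0,T]}I<\infty$, we get for every $t\le T$
$$
I(t)+2cE(t)\le C+CU(T)+C\sqrt{I^*}\log T+\tfrac12I^* .
$$
This bounds $I^*$ and $E(T)$ as claimed. The bound on $\nu^\eps$ then follows from \eqref{eq:virR}.
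\qed

\medskip\pf{Theorem~\ref{theo:confine}}
We have $\tr S_{\rm off}(\Omega_T)=\frac12\int_{t_0}^TV_0(\sigma_t)\,dt$. In view of Lemma~\ref{lem:vir}, it is enough to prove that
\begin{equation}\label{eq:U}
U(T)\le CT^{2\gamma}.
\end{equation}
We argue as in Lemma~\ref{lem:UI}, with the effective stress in place of the full stress. Fix $T$, a power of two $H$, a radius $R$, and an integer $J$ such that $r_J\le1/(HT)$. On $\Omega_{T+2}$, let
$$
\AAA^\eps:=|\Pi|+b^\eps\sigma^\eps\,dt\,dx,\qquad\hbox{so that}\quad|\AAA^\eps|\le E(T+2)+C\log T .
$$

\step{Step 1. For small $\eps$, \eqref{eq:future} holds on $[t_0,T]\times B(0,R)$, with a constant independent of $J$, $T$ and $R$.}
Let $r=r_j$ with $j\le J$. Consider sequences $x_\eps\to x$, $t_\eps\to t$ and $s_\eps\to s$ with $t_\eps\le s_\eps\le t_\eps+r^2$, and let $\varphi_\eps:=\varphi_0((\cdot-x_\eps)/r)$. We claim that
\begin{equation}\label{eq:claim}
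\limsup_{\eps\to0}\int_{t_\eps}^{s_\eps}\!\!\int\nabla^2\varphi_\eps:(\sigma^\eps\Id-S_\eps[\sigma^\eps])\le\frac C{r^2}\,|\Pi|\bigl([t,s]\times\overline B(x,2r)\bigr).
\end{equation}
Insert a continuous cut-off in time, compactly supported in $(t,s)$ and equal to $1$ on $[t+\delta,s-\delta]$. The part with the cut-off converges to an integral against $\Pi$, and is bounded as required. The upper limit of the rest is at most $Cr^{-2}(M\delta+\tr S(W_\delta))$, where $W_\delta$ is the closed $\delta$-neighbourhood of $W_0:=\{t,s\}\times\overline B(x,2r)$. As $\delta\to0$, $\tr S(W_\delta)$ tends to $\tr S(W_0)$. Since $S=-\Pi$ on time slices, \eqref{eq:claim} follows.

For small $\eps$, the set on the right of \eqref{eq:claim} lies in the cylinder which defines $D_j(t_\eps,x_\eps)$. If \eqref{eq:future} failed along a subsequence, compactness and \eqref{eq:local} would thus contradict \eqref{eq:claim}.

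\step{Step 2. Proof of \eqref{eq:U}.}
We cover $\{\tilde f^\eps\le H\}$ by five sets and bound the upper limit of their $\mm^\eps$-measures. Let $K_1,K_2$ be large.
\begin{itemize}
\item The points with $|x|\ge R$ have measure at most $CT^2/R^2$, by \eqref{eq:virial}.
\item The points with $\tilde f^\eps\le H$ and $\lambda_J>1$ have measure at most $CHTr_J^2\le C$, by \eqref{eq:lowdens} and Chebyshev's inequality.
\item If $\lambda_J\le1$, then $\sum_{j\le J}\lambda_j\le C+C\int_{|x-y|\ge2r_J}|x-y|^{2-d}\sigma^\eps(t,y)\,dy$. This kernel is bounded and upper semicontinuous. So the points with $\lambda_J\le1$ and $\sum_{j\le J}\lambda_j>K_1$ contribute at most $CE(T)/K_1$.
\item The exceptional set of Lemma~\ref{lem:count} has measure at most $CK_1|\AAA^\eps|/K_2$.
\item By Step 1, the remaining points belong to $\GG(CK_1K_2,J)$. By Lemma~\ref{lem:good}, they have measure at most $C_{K_1,K_2}T^{2\gamma}$.
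\end{itemize}
We let $R\to\infty$ and take the supremum over $H$. Together with Lemma~\ref{lem:vir}, this gives
$$
U(T)\le C_{K_1,K_2}T^{2\gamma}+C\Bigl(\frac1{K_1}+\frac{K_1}{K_2}\Bigr)\bigl(U(T)+\log^2T\bigr).
$$
Choosing first $K_1$ and then $K_2$ large, we absorb the finite quantity $U(T)$ and obtain \eqref{eq:U}.
\qed

\section{Final state - Proof of Theorems~\ref{theo:main} and~\ref{theo:atom}}\label{sec:final}

The estimate \eqref{eq:confine} shows that $\sigma_t$ is close to one atom at most times. The free energy extends this to all times.

\begin{lem}\label{lem:N}
For almost every $s>0$, we have $N(s)\le N(t)$ for all $t\ge s$.
\end{lem}

\pf{Lemma~\ref{lem:N}}
We have $\KK_\eps=\eps^{2-d}\KK_1(\cdot/\eps)$, where $\KK_1:=\KK*\eta$ is smooth, radial, and decreases to $0$. Let
$$
N^\eps(t):=\frac1{\KK_1(0)}\iint\KK_1\Bigl(\frac{x-y}\eps\Bigr)f^\eps(t,x)f^\eps(t,y)\,dx\,dy .
$$
Since $\tilde f^\eps\le C\eps^{-d}$, comparison with \eqref{eq:killed} gives $f^\eps(t)\le CP_{t-\eps^d,t}f^\eps(t-\eps^d)\le C\eps^{-d^2/2}$. Together with \eqref{eq:virial}, this shows that $\int f^\eps\log f^\eps=O(|\log\eps|)$ at each positive time. Multiplying the free energy by $\eps^{d-2}$, we deduce that $N^\eps(s)\le N^\eps(t)+o(1)$ for $0<s\le t$. Moreover $\limsup N^\eps(t)\le N(t)$, by narrow convergence.

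For $\eps\le r$ we have the pointwise bound
$$
\un_{|z|<r}\le\KK_1(z/\eps)/\KK_1(0)+Cr^{d-2}k_\eps(z)|z|^2 .
$$
By \eqref{eq:virial} and Fatou's lemma, for almost every $s$ there is a subsequence along which $V_\eps(f^\eps(s))$ is bounded by some $C_s$. Along it,
$$
N(s)\le(f_s\otimes f_s)(\{|x-y|<r\})\le\liminf N^\eps(s)+CC_sr^{d-2}\le N(t)+CC_sr^{d-2}.
$$
We let $r\to0$.
\qed

\medskip
We shall use the following case of H\"older's inequality, valid for any measure $\rho\ge0$:
\begin{equation}\label{eq:holder}
\iint_{x\ne y}\rho\otimes\rho\le\Bigl(\iint_{x\ne y}|x-y|^{2-d}\rho\otimes\rho\Bigr)^{2/d}\Bigl(\iint|x-y|^2\rho\otimes\rho\Bigr)^{1-2/d}.
\end{equation}
Let $m_1(t)$ be the weight of a largest atom of $f_t$, and let $x(t)$ be its position. If there is no atom, we set $m_1(t)=0$ and $x(t)=0$.

\begin{lem}\label{lem:one}
The limit $m^2:=\lim_{t\to\infty}N(t)$ exists. For every $\gamma\in(0,1/(2d)]$ and $t\ge2t_0$,
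$$
|m(t)-m|+\|\sigma_t-m\,\delta_{x(t)}\|_{TV}\le C\sqrt{\delta(t)},\qquad\delta(t):=t^{-1/d}+\int_{t/2}^\infty a .
$$
\end{lem}

\pf{Lemma~\ref{lem:one}}
Since $u_t$ is bounded, $f_t$ and $\sigma_t$ have the same atoms. Let $T\ge2t_0$. By \eqref{eq:confine} and \eqref{eq:holder}, there is a time $s\in[T/2,T]$, not exceptional for Lemma~\ref{lem:N}, such that
$$
m(s)^2-N(s)\le C\,T^{(2\gamma-1)2/d}\,T^{2\gamma(1-2/d)}=CT^{2\gamma-2/d}\le CT^{-1/d}.
$$
For all $t\ge T$, Lemma~\ref{lem:N} and \eqref{eq:mass} give
$$
N(s)\le N(t)\le m(t)^2\le m(s)^2\exp\Bigl(2\int_{T/2}^\infty a\Bigr)\le N(s)+C\delta(T).
$$
So $N(t)$ and $m(t)^2$ have a common limit $m^2$, and both are within $C\delta(t)$ of it. Finally $N(t)\le m_1(t)m(t)$, whence $(m(t)-m_1(t))^2\le m(t)^2-N(t)\le C\delta(t)$.
\qed

\medskip\pf{Theorem~\ref{theo:main}}
Take $\gamma=1/(2d)$. By \eqref{eq:ab} and Lemma~\ref{lem:one},
\begin{equation}\label{eq:rate}
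|m(t)-m|+\|\sigma_t-m\,\delta_{x(t)}\|_{TV}\le Ct^{-1/(8d)}=Ct^{-2\alpha}.
\end{equation}
It remains to study $u$. By \eqref{eq:KSe} and \eqref{eq:sigma},
$$
\partial_tu^\eps=\Delta u^\eps-\dv(u^\eps\nabla c^\eps)-a^\eps\tilde\sigma^\eps+\nu^\eps .
$$
Fubini's theorem and \eqref{eq:force} give $\|u^\eps\nabla c^\eps\|_{L^1}\le Cb^\eps$. We may assume that $t_1:=\sqrt t\ge2t_0$, since the left-hand side of \eqref{eq:main} never exceeds $2M$. We apply Duhamel's formula on $[t_1,t]$, use \eqref{eq:mass}, and let $\eps\to0$. This yields
$$
\|u_t-\Gamma_{t-t_1}*u_{t_1}\|_{L^1}\le C\int_{t_1}^t\frac{b(s)}{\sqrt{t-s}}\,ds+|m(t_1)-m(t)|+C\int_{t_1}^\infty a .
$$
Splitting the first integral at $s=t-t^\gamma$ and using \eqref{eq:ab}, we bound it by $Ct^{-\gamma/2}\log t$. The other two terms are at most $Ct_1^{-2\alpha}=Ct^{-\alpha}$. Last, $u_{t_1}$ has mass $M-m(t_1)$ and, by \eqref{eq:virial}, first moment at most $C\sqrt{t_1}$. Therefore
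$$
\|\Gamma_{t-t_1}*u_{t_1}-(M-m(t_1))\Gamma_t\|_{L^1}\le C\sqrt{t_1/t}=Ct^{-1/4}.
$$
Together with \eqref{eq:rate}, these estimates prove \eqref{eq:main}.
\qed

\medskip\pf{Theorem~\ref{theo:atom}}

\step{Step 1. Assertions {\rm(i)} and {\rm(ii)}.}
Assertion (i) follows from Lemmas~\ref{lem:N} and~\ref{lem:one}. For (ii), let $T:=M_2/M$. By \eqref{eq:virial} and Fatou's lemma, $\int_0^TV_0(f_s)\,ds\le(1+2d)MT$, and $f_s$ has second moment at most $(1+2d)M_2$ for $s\le T$. By \eqref{eq:holder}, there is a set of times $s$ of positive measure such that
$$
M^2-N(s)\le C_d\,M^{2/d}(MM_2)^{1-2/d}=C_d\,M\,M_2^{1-2/d}.
$$
Since $Mm\ge m^2\ge N(s)$, we obtain (ii).

\step{Step 2. A rate for $Q$.}
The function $Q^\eps$ does not depend on $\gamma$. We estimate it with the splitting for $\gamma=1/(2d)$. On the one hand, \eqref{eq:dilute} and \eqref{eq:ab} give
$$
Q^\eps(T)\ge\int u^\eps(T)q^\eps(T)\ge M-m^\eps(T)-CT^{-\gamma/2}.
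$$
On the other hand, $Q^\eps$ is nondecreasing, so \eqref{eq:sigmaq} gives
$$
Q^\eps(T')\le\frac1{T'}\int_{T'}^{2T'}\bigl(M-m^\eps(t)\bigr)\,dt+CT'^{\,\gamma-1}.
$$
By \eqref{eq:rate}, $\limsup_\eps\,(Q^\eps(T')-Q^\eps(T))\le CT^{-\alpha}$ for all large $T\le T'$.

\step{Step 3. A sharper splitting.}
From now on we take $\gamma:=\alpha/8$, pass to a further subsequence, and let $T$ be large. By Step 2 and Lemma~\ref{lem:n},
\begin{equation}\label{eq:ntail}
\limsup_{\eps\to0}n^\eps((T,T'))\le CT^{-\alpha}\qquad\forall\,T'>T .
\end{equation}
Hence $\int_T^\infty a\le CT^{-1/2}+Cn((T/2,\infty))\le CT^{-\alpha}$. Lemma~\ref{lem:one}, \eqref{eq:main} and \eqref{eq:mass} then give
\begin{gather}
|m(t)-m|+\|\sigma_t-m\,\delta_{x(t)}\|_{TV}+\|u_t-(M-m)\Gamma_t\|_{L^1}\le Ct^{-\alpha/2},\label{eq:sharp}\\
\limsup_{\eps\to0}\nu^\eps([T,2T]\times\R^d)\le CT^{-\alpha/2}.\label{eq:nu}
\end{gather}

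\step{Step 4. The centre of mass of $\sigma$ converges.}
Let $X^\eps(t):=\int x\,\sigma^\eps(t)$ and $X(t):=\int x\,d\sigma_t$. For $T\le t\le2T$, \eqref{eq:sigma} gives
$$
X^\eps(t)-X^\eps(T)=\int_T^ta^\eps X^\eps\,ds-\int_{[T,t]\times\R^d}x\,d\nu^\eps+\int_T^t\!\!\int\sigma^\eps\,\nabla\KK_\eps*u^\eps\,dx\,ds .
$$
We bound the upper limit of each term as $\eps\to0$. By \eqref{eq:confine}, the first one contributes at most $CT^{\gamma-\alpha}$. For the second one, we use $|x|\le R+C\varphi_R(x)/R$ together with \eqref{eq:nu}, Lemma~\ref{lem:vir} and \eqref{eq:U}. With $R=T^{\alpha/4+\gamma}$, its contribution is at most
$$
CRT^{-\alpha/2}+CT^{2\gamma}/R\le CT^{-\alpha/8}.
$$

For the third term, take $R:=T^{1/2-\alpha/6}$. Split $\nabla\KK_\eps$ into a near part $\zeta(|z|/R)\nabla\KK_\eps$ and a far part, where $\zeta$ is the cut-off used in Lemma~\ref{lem:core}. In \eqref{eq:pieces}, the pieces with label at most $T/2$ have a sum bounded by $CT^{-d/2}$. The other pieces are treated as in \eqref{eq:force}. So the near part of the force at time $s$ is bounded by
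$$
CRT^{-d/2}+C\int_{T/2<s'\le s-s^\gamma}(s-s')^{-1}\,n^\eps(ds').
$$
By \eqref{eq:ntail}, it contributes at most $CRT^{-1/2}+CT^{-\alpha}\log T$.

The far kernel is continuous, independent of $\eps$, and bounded by $CR^{1-d}$, so we may let $\eps\to0$. By \eqref{eq:sharp}, replacing $u_s$ by $(M-m)\Gamma_s$ changes the far force by at most $CR^{1-d}T^{-\alpha/2}$. Since $|\nabla\KK*\Gamma_s(x)|\le C|x|s^{-d/2}$, the far force created by $\Gamma_s$ is at most $C(|x|+R)T^{-d/2}$. As $d\ge3$, the far part contributes at most
$$
CR^{-2}T^{1-\alpha/2}+C(T^\gamma+R)T^{-1/2}\le CT^{-\alpha/6}.
$$

Altogether $|X(t)-X(T)|\le CT^{-\alpha/8}$ for $T\le t\le2T$. Summing over dyadic intervals, we find $X_\infty$ such that $|X(t)-X_\infty|\le Ct^{-\alpha/8}$. By the Cauchy-Schwarz inequality, \eqref{eq:confine} and \eqref{eq:sharp},
$$
|X(t)-m_1(t)x(t)|\le\bigl(I(t)\,(m(t)-m_1(t))\bigr)^{1/2}\le Ct^{\gamma-\alpha/4}=Ct^{-\alpha/8}.
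$$
Since $|m_1(t)-m|\le Ct^{-\alpha/2}$ and $m>0$, assertion (iii) holds with $x_\infty:=X_\infty/m$.
\qed

\end{document}
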